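\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\her}{\operatorname{her}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title{Single commutators in $C^*$-algebras without comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Single commutator, stable rank one, real rank zero, tracial state, property (T)}
\subjclass[2020]{Primary 46L05; Secondary 46L35, 47B47}

\begin{abstract}
Let $\A$ be a simple unital $C^*$-algebra with stable rank one or real rank zero whose quasitraces are traces. The last condition holds whenever $\A$ is exact. We prove that a nonscalar element of $\A$ is a single commutator if and only if it vanishes under every tracial state. No comparison hypothesis is needed, and $\A$ may be projectionless. The theorem covers the Jiang--Su algebra, reduced free group $C^*$-algebras, the non-classifiable algebras of Villadsen and Toms, and the crossed products of all free minimal $\mathbb Z^d$-actions. We also show that limit traces are dense in the tracial state space of an ultrapower of $\A$.
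\end{abstract}

\maketitle

\section{Introduction}

The commutator problem asks which elements of an algebra have the form $[x,y]=xy-yx$. It was solved for matrices by Shoda \cite{Sho}, for $\mathcal B(\mathcal H)$ by Brown and Pearcy \cite{BrPe}, and for type $\mathrm{II}_1$ factors by Wen, Fang, and Yao \cite{WFY}. For matrices, dimension-free norm bounds were recently found by Shen, Wang, and Zhi \cite{SWZ}; see also Tran \cite{Tra}.

In a $C^*$-algebra it is already difficult to write an element of trace zero as a finite sum of commutators. Fack \cite{Fac} did this for simple unital AF algebras. Marcoux \cite{Mar} and Kaftal, Ng, and Zhang \cite{KNZ} treated simple algebras with real rank zero and strict comparison, and Ng and Robert \cite{NR} treated pure algebras whose quasitraces are traces. Some hypothesis is necessary: Robert \cite[Theorem 1.4]{Rob} constructed a simple unital AH algebra in which no fixed number of commutators suffices, even approximately.

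Cui and Ma \cite{CM} reached a single commutator in simple unital algebras with real rank zero and strict comparison of projections, assuming also unique trace or stable rank one. They settled the simple unital purely infinite case as well, and left open the Jiang--Su algebra $\mathcal Z$ and the algebras $C_r^*(\mathbb F_n)$. Since then, Burgstaller \cite{Bur} has treated self-adjoint elements of $\mathcal Z$, and Ravnanger \cite{Rav} has shown that commutators are dense in the kernel of the trace of a selfless algebra. All these results concern algebras with good comparison properties. The purpose of this paper is to solve the single-commutator problem without any such property.

We write $\mathcal T(\A)$ for the set of tracial states of a unital $C^*$-algebra $\A$, and
\[
 \mathfrak c(\A)=\{[x,y]\colon x,y\in\A\},\qquad
 \A_0=\{T\in\A\colon \tau(T)=0\text{ for all }\tau\in\mathcal T(\A)\}.
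\]
Thus $\A_0=\A$ if there is no tracial state. By a \emph{quasitrace} we mean a bounded $2$-quasitrace \cite{BH}. On a unital exact $C^*$-algebra every quasitrace is a trace, by Haagerup's theorem \cite{Haa2}. The main results are the following.

\begin{theorem}\label{thm single}
Let $\A$ be a simple unital $C^*$-algebra whose quasitraces are traces. If $\A$ has stable rank one or real rank zero, then
\[
 \mathfrak c(\A)=\A_0\setminus\{\lambda1\colon\lambda\neq0\}.
\]
\end{theorem}

\begin{theorem}\label{thm sums}
There is a universal constant $C$ with the following property. If $\A$ is as in Theorem~\ref{thm single} and is infinite-dimensional, then every $T\in\A_0$ can be written as
\[
 T=\sum_{i=1}^{34}[x_i,y_i],\qquad \|x_i\|\|y_i\|\leqslant C\|T\|.
\]
\end{theorem}

\begin{corollary}\label{cor ultra}
Let $\A$ be as in Theorem~\ref{thm sums}, with $\mathcal T(\A)\ne\emptyset$, and let $\A_\omega$ be its ultrapower along a free ultrafilter $\omega$ on $\mathbb N$. Then the limit traces $(a_n)\mapsto\lim_\omega\tau_n(a_n)$, where $\tau_n\in\mathcal T(\A)$, are weak$^*$ dense in $\mathcal T(\A_\omega)$. In particular, if $\A$ has a unique tracial state, then so does $\A_\omega$.
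\end{corollary}

The following simple algebras are exact, have tracial states, and have stable rank one. In each of them, therefore, $\mathfrak c(\A)=\A_0$.
\begin{enumerate}
\item The algebras $\mathcal Z$ \cite{Ror2} and $C_r^*(\mathbb F_n)$, $2\leqslant n\leqslant\infty$ \cite{DHR}. This settles both cases left open in \cite{CM}.
\item Simple unital AH algebras with diagonal connecting maps \cite{EHT}. These include the examples of Villadsen \cite{Vil} and Toms \cite{Tom}, which fail strict comparison.
\item Crossed products $C(X)\rtimes\mathbb Z^d$ of free minimal actions on compact metrizable spaces, of arbitrary mean dimension \cite{LN}.
\end{enumerate}
Theorem~\ref{thm single} also contains \cite[Theorem 1.2]{CM}. For exact algebras, it shows that real rank zero alone suffices in \cite[Theorem 1.1]{CM}.

Ozawa \cite{Oza} proved Corollary~\ref{cor ultra} for exact $\mathcal Z$-stable algebras. Its analogue for quasitraces is equivalent to a comparison property \cite{APRT}. There is no conflict, because ultrapowers are not exact and quasitraces need not be traces \cite{OAI}.

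Robert's example shows that the rank hypothesis in Theorem~\ref{thm single} cannot be omitted. We do not know whether the hypothesis on quasitraces can be omitted, and we obtain no norm bound for the single commutator.

\section{Proofs}

The argument has three parts. Lemmas~\ref{lem pinch} and \ref{lem moments} replace comparison, and give the basic estimate in real rank zero (Proposition~\ref{prop rr0}). A quotient of $\ell^\infty(\A)$ then carries this estimate to stable rank one, and leads to Theorem~\ref{thm sums}. Finally, similarity transformations reduce a bounded sum of commutators to a single one.

We write $\her(a)$ for the hereditary subalgebra generated by $a\geqslant0$, $\precsim$ for Cuntz subequivalence, and $a^{\oplus k}$ for a direct sum of $k$ copies of $a$. The notation $f\lhd g$ means that $f$ and $g$ are positive contractions with $gf=f$. In that case, any finite chain $f\lhd f_1\lhd\dots\lhd f_k$ can be found among the functions of $g$ that vanish at $0$. We use the following known facts.

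\begin{enumerate}
\item[(F1)] If $a=a^*\leqslant b$ and $b\geqslant0$, then $a_+\precsim b$. If $a\precsim b$ and $\eps>0$, then every positive element of $\her((a-\eps)_+)$ has the form $zz^*$ with $z^*z\in\her(b)$ \cite{Ror1}.
\item[(F2)] In stable rank one, $a\oplus c\precsim b\oplus(c-\eps)_+$ with $\eps>0$ implies $a\precsim b$ \cite[Theorem 4.3]{RW}.
\item[(F3)] In a simple unital infinite-dimensional $C^*$-algebra, every nonzero hereditary subalgebra contains, for each $k$, a hereditary subalgebra of the form $M_k(\B)$ with $\B\ne0$ (Glimm's lemma).
\item[(F4)] If $\Q$ has real rank zero, then its Murray--von Neumann monoid $V(\Q)$ has refinement: if $\sum x_i=\sum y_j$, then there are $z_{ij}$ with $x_i=\sum_jz_{ij}$ and $y_j=\sum_iz_{ij}$ \cite{Zha,AP}.
\item[(F5)] A unital $C^*$-algebra with real rank zero and no finite-dimensional representation contains, for each $n$, a unital finite-dimensional subalgebra whose summands all have matrix size at least $n$ \cite{PR}.
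\item[(F6)] For unital $\Q$, every state on $K_0(\Q)$ is induced by a quasitrace \cite{BR}. If $s(g)>0$ for every state $s$, then $Mg\in K_0(\Q)^+$ for some $M\geqslant1$ \cite[Chapter 4]{Goo}.
\end{enumerate}

Call a projection $p\in\Q$ \emph{divisible} if $p=0$ or $p\Q p$ satisfies the conclusion of (F5). Then there is a unital $*$-homomorphism $M_k\oplus M_l\to p\Q p$ for all coprime $k,l$, since every large integer is a nonnegative integer combination of $k$ and $l$. Given projections $e_1,\dots,e_N$ with sum $1$, we call $P(x)=\sum_le_lxe_l$ the associated \emph{pinching}.

The first lemma says that an off-diagonal element is approximately a short sum of commutators, however many blocks there are. It uses the passage from property (T) to $L^p$-spaces found in \cite{BFGM,Oli}. Expanders were applied to commutators of matrices in \cite{Tra}.

\begin{lemma}\label{lem pinch}
There is a universal constant $C_0$ with the following property. Let $\Q$ be a unital $C^*$-algebra, and let $P$ be the pinching associated with divisible projections $e_1,\dots,e_N$. Then every $Z=Z^*\in\Q$ with $P(Z)=0$ is a norm limit of sums $\sum_{s=1}^6[x_s,y_s]$ with $\|x_s\|\|y_s\|\leqslant C_0\|Z\|$.
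\end{lemma}

\begin{proof}
The group $\Gamma=SL_3(\mathbb Z)$ is generated by six elementary matrices $g_1,\dots,g_6$ and has property (T) \cite{BHV}. So there is $\kappa\geqslant1$ such that, in every unitary representation,
\begin{equation}\label{eq T}
 \|g\xi-\xi\|\leqslant\kappa\max_s\|g_s\xi-\xi\|\qquad\text{for all }g\in\Gamma\text{ and all }\xi.
\end{equation}
For each prime $p$, the Steinberg representation of $SL_3(\mathbb F_p)$ gives an irreducible representation of $\Gamma$ of dimension $p^3$ with finite image. Choose $2N$ distinct primes $p_l,p_l'$ and unital homomorphisms $M_{p_l^3}\oplus M_{p_l'^3}\to e_l\Q e_l$. Together they give a homomorphism $\rho\colon\Gamma\to\mathcal U(\Q)$ with finite image that commutes with each $e_l$. The $2N$ representations are inequivalent, so each $e_l$ lies in the span of $\rho(\Gamma)$. Put $\alpha_g=\operatorname{Ad}\rho(g)$, and let $E$ be the average of these automorphisms over $\rho(\Gamma)$. Then $PE=E$ and $P\alpha_g=\alpha_gP$.

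Let $\varphi$ be a self-adjoint functional of norm one with $\varphi\circ P=0$. We claim that
\begin{equation}\label{eq gap}
 \delta:=\max_s\|\varphi\circ\alpha_{g_s}-\varphi\|\geqslant(8\kappa)^{-4}.
\end{equation}
We may assume $\delta\leqslant1$. Let $\psi=\varphi\circ\alpha_{g_s}$, and let $p\in\Q^{**}$ be the support of $\varphi_+$. Since $\psi(p)\geqslant\|\varphi_+\|-\delta=\|\psi_+\|-\delta$, we have $\psi_+(1-p)+\psi_-(p)\leqslant\delta$. By the Cauchy--Schwarz inequality,
\[
 \|\varphi_+-\psi_+\|\leqslant\|(\varphi-\psi)(p\cdot p)\|+\psi_-(p)+\|\psi_+(p\cdot p)-\psi_+\|\leqslant2\delta+2\sqrt\delta\leqslant4\sqrt\delta.
\]
In the standard form of $\Q^{**}$ \cite{Haa1}, the action $\alpha$ is implemented by a unitary representation of $\Gamma$. Positive functionals $\mu,\nu$ correspond equivariantly to vectors $\xi_\mu,\xi_\nu$, and
\[
 \|\xi_\mu-\xi_\nu\|^2\leqslant\|\mu-\nu\|\leqslant\|\xi_\mu-\xi_\nu\|\,\|\xi_\mu+\xi_\nu\|.
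\]
Hence \eqref{eq T} gives $\|\varphi_+\circ\alpha_g-\varphi_+\|\leqslant4\kappa\delta^{1/4}$ for all $g$. The same holds for $\varphi_-$. Averaging over $g$ and using $\varphi\circ E=0$, we get $1\leqslant8\kappa\delta^{1/4}$. This proves \eqref{eq gap}.

For an arbitrary self-adjoint functional $\varphi$, apply \eqref{eq gap} to a multiple of $\varphi-\varphi\circ P$. With $C_0=2(8\kappa)^4$ this gives
\[
 \varphi(Z)\leqslant\|\varphi-\varphi\circ P\|\,\|Z\|\leqslant C_0\|Z\|\sum_s\|\varphi\circ\alpha_{g_s}-\varphi\|.
\]
By the Hahn--Banach theorem, $Z$ is a limit of sums $\sum_s(\alpha_{g_s}(z_s)-z_s)$ with $\|z_s\|\leqslant C_0\|Z\|$. Finally, $\alpha_g(z)-z=[\rho(g),z\rho(g)^*]$.
\end{proof}

The next lemma combines arbitrarily many partial isometries into one element with controlled fourth moments. The Boolean model in its proof goes back to Vaught and Dobbertin \cite{Dob}.

\begin{lemma}\label{lem moments}
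Let $\Q$ be a unital $C^*$-algebra with real rank zero in which every projection is divisible. Let $p_1,q_1,\dots,p_k,q_k$ be commuting projections with $p_\alpha\sim q_\alpha$. Suppose that $a=\sum p_\alpha$ and $b=\sum q_\alpha$ have norm at most $m$. Then there are $X\in\Q$ and a pinching $P$ such that
\[
 P(X^*X)=a,\quad P(XX^*)=b,\quad P\big((X^*X)^2\big)\leqslant2m^2,\quad P\big((XX^*)^2\big)\leqslant2m^2.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a Boolean model.} Applying (F4) to atoms gives the following splitting property.
\begin{enumerate}
\item[$(*)$] Suppose that $p$ belongs to a finite Boolean algebra of projections in $\Q$, and that $[p]=x_1+\dots+x_r$ in $V(\Q)$. Then, in a larger finite Boolean algebra, $p$ is a sum of projections with classes $x_1,\dots,x_r$.
\end{enumerate}
By countably many applications of $(*)$, we find a countable Boolean algebra $\mathfrak B$ of commuting projections, containing all $p_\alpha$ and $q_\alpha$, with two properties.
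\begin{enumerate}
\item[(i)] If $p,p',q\in\mathfrak B$, $p'\leqslant p$, and $p\sim q$, then some $q'\leqslant q$ in $\mathfrak B$ satisfies $q'\sim p'$ and $q-q'\sim p-p'$.
\item[(ii)] For each $n$, every $p\in\mathfrak B$ is the sum of $n$ mutually equivalent elements of $\mathfrak B$ and $n+1$ further mutually equivalent elements of $\mathfrak B$.
\end{enumerate}
Identify $\mathfrak B$ with the clopen subsets of its Stone space $\Omega$. A \emph{move} is a homeomorphism $\theta$ between clopen sets such that $\theta(r)\sim r$ for every clopen subset $r$ of its domain. Moves are closed under inverses, composition, restriction to clopen sets, and finite disjoint unions. If $p\sim q$, then (i) allows us to refine matched partitions of $p$ and $q$ alternately. In the limit we obtain a move from $p$ onto $q$.

\emph{Step 2: avoiding a relation.} Let $p\sim q$, and let $R\subseteq\Omega\times\Omega$ be closed, with all horizontal and vertical sections of cardinality at most $D$. We claim that some move from $p$ onto $q$ has graph disjoint from $R$.

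Start with any move $\theta_0\colon p\to q$. By (ii), $p$ is a union of two towers of height at least $2D$, and we treat each separately. Write a tower as $\bigsqcup_{i=1}^n\sigma_i(r)$, where the $\sigma_i$ are moves. For $x\in r$, join $i$ to $j$ if $(\sigma_ix,\theta_0\sigma_jx)\notin R$. This bipartite graph has minimal degree at least $n-D\geqslant n/2$, so it has a perfect matching $i\mapsto j(i)$ by Hall's theorem. Since $R$ is closed, the same matching works near $x$. By compactness we may choose the matching locally constant in $x$. Then $\sigma_ix\mapsto\theta_0\sigma_{j(i)}x$ is the required move.

\emph{Step 3: removing short cycles.} A finite family of moves $\theta_\alpha$ defines a bipartite multigraph on a left and a right copy of $\Omega$, with an edge labelled $\alpha$ from $x$ to $\theta_\alpha x$. After subdividing the pairs $(p_\alpha,q_\alpha)$, we shall choose moves $\theta_\alpha\colon p_\alpha\to q_\alpha$ so that this graph has no cycle of length $2$ or $4$. Subdividing does not change $a$ or $b$.

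Suppose that a graph $G$ without such cycles has been built, and that a pair $(p,q)$ is to be added. Let $R_G$ consist of the pairs of a left and a right vertex joined by a walk of length $1$ or $3$. It is a finite union of graphs of moves, so Step 2 gives a move $\theta\colon p\to q$ avoiding $R_G$. By compactness, $p$ has a clopen partition $(p^l)$ such that no edge of $G$ joins $p^l$ on the left to $q^l:=\theta(p^l)$ on the right.

Now discard $\theta$ and add the pairs $(p^l,q^l)$ one at a time. At each stage use a move $p^l\to q^l$ that avoids $R_{G'}$, where $G'$ is the current graph. Then no cycle of length $2$ or $4$ contains exactly one new edge. New edges are disjoint, so a $4$-cycle with two new edges would contain an edge of $G'$ from $p^l$ to $q^l$. There is no such edge in $G$, and the edges added earlier start outside $p^l$. This completes the induction.

\emph{Step 4: the moments.} By Step 3, the moves
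\[
 \theta_\beta^{-1}\theta_\alpha\quad(\alpha\ne\beta),\qquad
 \theta_\delta^{-1}\theta_\gamma\theta_\beta^{-1}\theta_\alpha\quad(\alpha\ne\beta,\ \beta\ne\gamma,\ \gamma\ne\delta)
\]
have no fixed points. Neither do the same words with $\theta$ and $\theta^{-1}$ interchanged. Choose a clopen partition $(e_l)$ of $\Omega$ such that each of these words maps each $e_l$ into its complement. Let $P$ be the associated pinching.

Let $\mathfrak F\subseteq\mathfrak B$ be a finite Boolean algebra containing the $p_\alpha$, the $q_\alpha$, and the images of the $e_l$ under all words of length at most $4$. Partition $p_\alpha$ finely, and add up partial isometries from each piece onto its image under $\theta_\alpha$. This gives $v_\alpha\in\Q$ with $v_\alpha^*v_\alpha=p_\alpha$, $v_\alpha v_\alpha^*=q_\alpha$, and
\[
 v_\alpha r=\theta_\alpha(rp_\alpha)v_\alpha,\qquad v_\alpha^*r=\theta_\alpha^{-1}(rq_\alpha)v_\alpha^*\qquad(r\in\mathfrak F).
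\]
Thus $P$ annihilates $v_\beta^*v_\alpha$ and $v_\delta^*v_\gamma v_\beta^*v_\alpha$ for indices as above. It also annihilates $v_\delta^*q_\beta v_\alpha$ when $\delta\ne\alpha$.

Put $X=\sum v_\alpha$ and $N=X^*X-a=\sum_{\alpha\ne\beta}v_\beta^*v_\alpha$. Then $P(N)=0$, and
\[
 P\big((X^*X)^2\big)=a^2+P(N^2)=a^2+P\Big(\sum_\alpha v_\alpha^*(b-q_\alpha)v_\alpha\Big)\leqslant2m^2.
\]
The computation for $XX^*$ is symmetric.
\end{proof}

We can now prove the basic estimate. The number of partial isometries in its proof is uncontrolled, but it does not affect the constant. Truncation by means of fourth moments is familiar from the noncommutative Khintchine inequality \cite{HM}.

\begin{proposition}\label{prop rr0}
For each $\eps>0$ there is a constant $C_1(\eps)$ with the following property. Let $\Q$ be as in Lemma~\ref{lem moments}, and let $e\in\Q$ be a full projection. Let $h\in e\Q e$ be a self-adjoint contraction that vanishes under every quasitrace of $\Q$. Then there are $x_i,y_i\in e\Q e$ with
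\[
 \Big\|h-\sum_{i=1}^7[x_i,y_i]\Big\|<\eps,\qquad\|x_i\|\|y_i\|\leqslant C_1(\eps).
\]
\end{proposition}

\begin{proof}
We work in $e\Q e$, identify its monoid with $V(\Q)$, and put $u=[e]$. Fix $n$. Choose $h'$ with spectrum in $\frac1n\mathbb Z\cap[-1,1]$ and $\|h-h'\|<1/n$. Put
\[
 x_\pm=\sum_{j=1}^n\big[1_{[j,n]}(\pm nh')\big]\in V(\Q).
\]
Quasitraces are monotone, and linear on commutative subalgebras. So (F6) gives $|s(x_+)-s(x_-)|<1$ for every state $s$ normalized at $u$. By (F6) again, there are $M\geqslant1$ and $z,w\in V(\Q)$ with
\[
 Mx_++z+w=Mx_-+Mu+w.
\]
Then $s(z)<2M$ for all such $s$, so $M'z+w'\leqslant2MM'u+w'$ for some $M'\geqslant1$ and $w'\in V(\Q)$. Both relations can be iterated without multiplying $w$ or $w'$. Take a multiple $t$ of $M'$ with $w+w'\leqslant tMu$, and put $N=tM$, $y_+=tz+w$, and $y_-=Nu+w$. Then
\[
 Nx_++y_+=Nx_-+y_-,\qquad y_\pm\leqslant3Nu.
\]
By (F4), each of $y_\pm$ is a sum of $3N$ classes below $u$. By $(*)$, we may represent these classes by projections that commute with each other and with $h'$.

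Let $m=N(n+3)$. We now have commuting projections $P_1,\dots,P_m,Q_1,\dots,Q_m$ with $\sum[P_i]=\sum[Q_j]$. Their sums $a=\sum P_i$ and $b=\sum Q_j$ satisfy
\[
 \|a-b-Nnh'\|\leqslant3N,\qquad\text{and hence}\qquad\|m^{-1}(a-b)-h\|\leqslant7/n.
\]
By (F4) and $(*)$, we can write $P_i=\sum_jp_{ij}$ and $Q_j=\sum_iq_{ij}$ with commuting projections $p_{ij}\sim q_{ij}$. Let $X$ and $P$ be given by Lemma~\ref{lem moments}, and replace $X$ by $m^{-1/2}X$.

For $R\geqslant1$ put $Y=Xg(X^*X)$, where $g(t)=\min(1,R/t)^{1/2}$. Then $Y^*Y=\min(X^*X,R)$ and $YY^*=\min(XX^*,R)$. Since $0\leqslant t-\min(t,R)\leqslant t^2/(4R)$, the moment bounds give
\[
 \big\|P([Y^*,Y])-m^{-1}(a-b)\big\|\leqslant\frac1{2R}.
\]
Lemma~\ref{lem pinch} applies to $P([Y^*,Y])-[Y^*,Y]$, whose norm is at most $2R$. Taking $n$ and $R$ large in terms of $\eps$ finishes the proof.
\end{proof}

From now on, $\A$ is as in Theorem~\ref{thm single} and is infinite-dimensional. The next lemma shows that stable rank one gives real rank zero up to an error that is small in the Cuntz order. A tracial version was proved by Fu \cite{Fu}. The use of Schur complements follows \cite{BP}.

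\begin{lemma}\label{lem cut}
Suppose that $\A$ has stable rank one. Let $h=h^*\in\A$, $0\ne c\in\A_+$, and $\eps>0$. Then there are $h'=h'^*\in\A$ and $\delta>0$ with $\|h-h'\|<\eps$ and $(\delta^2-h'^2)_+\precsim c$.
\end{lemma}

\begin{proof}
Let $\B=\her(c)$. The algebra $\widetilde\B=\B+\mathbb C1$ has stable rank one. By simplicity, there is a row $r=(r_1,\dots,r_N)$ over $\overline{\A c}$ with $rr^*=1$. Put $p=r^*r$ and $q=1-p$. The map $x\mapsto r^*xr$ is an isomorphism of $\A$ onto $pM_N(\B)p$.

Consider $H=r^*hr+q\in M_N(\widetilde\B)$. For $k=1,\dots,N-1$ in turn, perturb the entry $H_{k,k+1}$ and its adjoint $H_{k+1,k}$ so that the submatrix $(H_{i,j+1})_{i,j\leqslant k}$ becomes invertible. This is possible because the only entry of this submatrix that changes is the last one, and its Schur complement can be made invertible by a small perturbation. The earlier submatrices are not affected.

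We obtain a self-adjoint $H'$ arbitrarily close to $H$. In any representation, a vector $\xi=(\xi_1,\dots,\xi_N)$ can be recovered boundedly from $H'\xi$ and $\xi_1$. Hence $H'^2+e_{11}\geqslant\delta^2$ for some $\delta>0$.

Put $S=p-(qH'q)^{-1}qH'p\in M_N(\B)$, with the inverse taken in the corner $q$. Then $k:=H'S$ is self-adjoint, lies in the corner $p$, and is close to $r^*hr$. Moreover
\[
 k^2+S^*e_{11}S\geqslant\delta^2S^*S\geqslant\delta^2p.
\]
So $h'=rkr^*$ satisfies $\delta^2-h'^2\leqslant y^*y$, where $y\in\overline{c\A}$ is the first entry of the column $Sr^*$. Now apply (F1).
\end{proof}

Fix $0\ne c\in\A_+$. If $\A$ has real rank zero, put $c_n=0$ for all $n$. Otherwise use (F3) to choose $0\ne c_n\in\A_+$ with $c_n^{\oplus n}\precsim c$. Let $\I\subseteq\ell^\infty(\A)$ be the closure of the ideal
\[
 \{(x_n)\colon\text{there is $k$ such that }x_n^*x_n\precsim c_n^{\oplus k}\text{ for all }n\}.
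\]
Let $\pi\colon\ell^\infty(\A)\to\Q_c$ be the quotient map, and regard $\A$ as the constant sequences. Call a positive sequence $(s_n)$ \emph{negligible} if, for each $L$, we have $s_n^{\oplus L}\precsim c$ for all large $n$. If $y\in\I_+$ and $\phi\geqslant0$ is continuous and vanishes near $0$, then $\phi(y)$ is negligible by (F1).

\begin{lemma}\label{lem quotient}
\begin{enumerate}
\item[(a)] $\Q_c$ has real rank zero, and its full corners have no finite-dimensional representations.
\item[(b)] If $a,b\in\ell^\infty(\A)_+$ and $\pi(a)\precsim\pi(b)^{\oplus k}$, then $(a_n-\frac13)_+\precsim b_n^{\oplus k}\oplus s_n$ for a negligible sequence $(s_n)$. If $\A$ has real rank zero, one can take $s_n=0$.
\item[(c)] If $0\neq f\lhd g$ in $\A$, then there is a sequence $a=(a_n)$ in $\her(g)$ such that $f\lhd a_n$ for all $n$ and $\pi(a)$ is a full projection.
\end{enumerate}
\end{lemma}

\begin{proof}
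(a) Let $(h_n)$ be self-adjoint and let $\eps>0$. Choose self-adjoint $h_n'$ within $\eps$ of $h_n$, and $\delta_n>0$, with $(\delta_n^2-h_n'^2)_+\precsim c_n$. Here we use Lemma~\ref{lem cut} or real rank zero. Put $k_n=h_n'+\eps\sigma(h_n'/\delta_n)$, where $\sigma(t)=\max(-1,\min(t,1))$. Then $(\eps-|k_n|)_+\precsim c_n$. So $\pi(k)$ is invertible, and it is within $2\eps$ of $\pi(h)$.

A finite-dimensional representation of a full corner would induce one of $\Q_c$, and hence one of $\A$. This is impossible.

(b) Choose $r_i\in\ell^\infty(\A)$ such that $d=a-\sum_{i=1}^kr_ibr_i^*$ satisfies $\|\pi(d)\|<\frac16$. Then $y=(d-\frac16)_+\in\I$, and $a-\frac13\leqslant\sum r_ibr_i^*+(y-\frac16)_+$. Apply (F1).

(c) Choose $f\lhd f_1\lhd f_2$ in $\her(g)$, and write $\Phi_t(x)=t+(1-t)^{1/2}x(1-t)^{1/2}$. By (a), $\her(\pi(f_2))$ has an approximate unit of projections. If $p$ is far enough along it, then $\Phi_{\pi(f_2)}(p)$ is close to $p$ and acts as a unit on $\pi(f_1)$. So its spectral projection $e$ near $1$ satisfies $\pi(f_1)\lhd e$. Lift $e$ to a positive contraction $a'\in\ell^\infty(\her(g))$, and put $a=\Phi_{f_1}(a')$. Then $\pi(a)=e$ and $f\lhd a_n$. The projection $e$ is full because $f$ is full in $\A$.
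\end{proof}

The first consequence is a halving property with a universal constant.

\begin{lemma}\label{lem half}
Let $0\ne f\lhd g$ in $\A$. Then there are contractions $y,z_1,\dots,z_6\in\her(g)$ with
\[
 y^2=0,\qquad z_i^*z_i\in\her\big((y^*y-\tfrac12)_+\big),\qquad f\lhd\sum_{i=1}^6z_iz_i^*.
\]
Consequently, every projection in every $\Q_c$ is divisible.
\end{lemma}

\begin{proof}
Choose $f\lhd f_1\lhd f_2\lhd f_3$ in $\her(g)$, and take $c=(f_2-\frac12)_+$. Let $a$ be given by Lemma~\ref{lem quotient}(c) for $f_2\lhd f_3$, and put $e=\pi(a)$. By Lemma~\ref{lem quotient}(a) and (F5) with $n=2$, there is a partial isometry $w\in e\Q_ce$ with $w^2=0$ and $e\precsim(w^*w)^{\oplus3}$.

Lift $w$ to a contraction $x$, and $w^*w-ww^*$ to a self-adjoint contraction $k$, both in $\ell^\infty(\her(g))$. Then $y=k_-xk_+$ is a square-zero lift of $w$. Put $b_n=(y_n^*y_n-\frac12)_+$. Lemma~\ref{lem quotient}(b) gives
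\[
 f_2\precsim(a_n-\tfrac13)_+\precsim b_n^{\oplus3}\oplus s_n.
\]
In real rank zero, $s_n=0$. In stable rank one, $f_2\oplus f_2\precsim b_n^{\oplus6}\oplus(f_2-\frac12)_+$ for large $n$, and (F2) applies. In both cases $f_2\precsim b_n^{\oplus6}$ for some $n$. By (F1), $f_1=\sum_{i=1}^6z_iz_i^*$ with $z_i^*z_i\in\her(b_n)$. This proves the first assertion.

Now let $c$ be arbitrary, and let $p\in\Q_c$ be a nonzero projection. Choose lifts $f\lhd g\lhd g'$ of $p$. Apply the first assertion in each coordinate, using zeros where $f_n=0$. The resulting elements $\pi(y),\pi(z_i)$ lie in $p\Q_cp$. Also $z_i=z_i\phi(y^*y)$, where $\phi(0)=0$ and $\phi=1$ on $[\frac12,1]$. A character of $p\Q_cp$ would annihilate $\pi(y)$, hence each $\pi(z_i)$, and hence $p$. So no corner of $\Q_c$ has a character.

In real rank zero, projections lift from quotients \cite{BP}. If some corner had a finite-dimensional irreducible representation, then lifting a rank-one projection would give a corner with a character. So (F5) applies to every nonzero corner.
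\end{proof}

We next pull Proposition~\ref{prop rr0} back to $\A$. This is the only place where the hypothesis on quasitraces is used.

\begin{lemma}\label{lem step}
There is a universal constant $C_2$ with the following property. Let $0\ne d\lhd d'$ in $\A$, and let $D\in\her(d)\cap\A_0$. Then there are $x_i,y_i\in\her(d')$ with
\[
 \Big\|D-\sum_{i=1}^{16}[x_i,y_i]\Big\|\leqslant\frac1{12}\|D\|,\qquad\|x_i\|\|y_i\|\leqslant C_2\|D\|.
\]
\end{lemma}

\begin{proof}
Assume $\|D\|=1$ and take $c=d$. Let $e=\pi(a)$ be given by Lemma~\ref{lem quotient}(c) for $d\lhd d'$, so that $\pi(D)\in e\Q_ce$. Every quasitrace of $\Q_c$ restricts to a trace on $\A$. Hence Proposition~\ref{prop rr0} applies, with $\eps=\frac1{48}$, to the real and imaginary parts of $\pi(D)$.

Lift the resulting fourteen pairs to $\ell^\infty(\her(d'))$ without increasing norms, and put $Z=D-\sum_{i=1}^{14}[x_i,y_i]$. There is $Z_0\in\I\cap\ell^\infty(\her(d'))$ with $\|Z-Z_0\|<\frac1{24}$. Put $y=Z_0^*Z_0+Z_0Z_0^*$. Choose functions $\phi\lhd\phi_1\lhd\phi_2$, vanishing near $0$, such that $Z'=\phi(y)Z_0\phi(y)$ still satisfies $\|Z-Z'\|<\frac1{24}$. Note that $\|Z'\|$ has a universal bound.

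Take an integer $L>24\|Z'\|$, and then $n$ with $\phi_2(y_n)^{\oplus L}\precsim d$. By (F1), there are $z_1,\dots,z_L\in\her(d')$ with $z_i^*z_j=\delta_{ij}\phi_1(y_n)$. Put $F=Z_n'$ and
\[
 U=\sum_{i<L}\Big(1-\frac iL\Big)z_iFz_{i+1}^*,\qquad J=\sum_{i<L}z_{i+1}z_i^*.
\]
Then $\|U\|\leqslant\|F\|$, $\|J\|\leqslant1$, and
\[
 F=[Fz_1^*,z_1]+[U,J]+\frac1L\sum_{i=1}^Lz_iFz_i^*.
\]
The summands of the last term are orthogonal, so its norm is less than $\frac1{24}$. The $n$th coordinate gives the required elements.
\end{proof}

The approximation is made exact by Fack's method \cite{Fac}, in the form for positive elements used by Robert \cite{Rob}.

\begin{proposition}\label{prop sums}
There is a universal constant $C$ with the following property. If $f\lhd g$ in $\A$ and $D\in\her(f)\cap\A_0$, then $D=\sum_{i=1}^{34}[x_i,y_i]$ with $x_i,y_i\in\her(g)$ and $\|x_i\|\|y_i\|\leqslant C\|D\|$.
\end{proposition}

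\begin{proof}
Assume $f\neq0$. Fix functions $\phi_1\lhd\phi_2$ that vanish near $0$, with $\phi_1=1$ on $[\frac12,1]$. Start with $(f_0,g_0)=(f,g)$. Given $f_{j-1}\lhd g_{j-1}$, let $w_j$ and $z_{j,1},\dots,z_{j,6}$ be the elements $y$ and $z_i$ of Lemma~\ref{lem half}. Put
\[
 d_j=(w_j^*w_j-\tfrac12)_+,\quad d_j'=\phi_1(w_j^*w_j),\quad f_j=\phi_1(w_jw_j^*),\quad g_j=\phi_2(w_jw_j^*).
\]
Since $w_j^2=0$, the algebras $\B_j=\her(w_j^*w_j)\subseteq\her(g)$ are mutually orthogonal.

Let $u_j$ be the contraction $w_j\rho(w_j^*w_j)$, where $\rho(t)=(\phi_2(t)/t)^{1/2}$. Then $u_jd_j'=f_ju_j$ and $u_j^*u_jd_j'=d_j'$. So the contractions $t_i=u_j^*z_{j+1,i}$ satisfy $d_j'\lhd\sum t_it_i^*$. For $E\in\her(d_j')$ we obtain
\begin{equation}\label{eq move}
 E=\sum_{i=1}^6[t_i,t_i^*E]+E',\qquad E'=\sum_{i=1}^6t_i^*Et_i\in\her(d_{j+1}),\qquad\|E'\|\leqslant6\|E\|.
\end{equation}
The factors lie in the hereditary subalgebra generated by $\B_j$ and $\B_{j+1}$.

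The same formula with $t_i=z_{1,i}$ writes $D$ as a sum of six commutators and an element $D_1\in\her(d_1)\cap\A_0$ with $\|D_1\|\leqslant6\|D\|$. Given $D_j\in\her(d_j)\cap\A_0$, apply Lemma~\ref{lem step}, and then apply \eqref{eq move} to the error. This produces $D_{j+1}\in\her(d_{j+1})\cap\A_0$ with $\|D_{j+1}\|\leqslant\frac12\|D_j\|$.

Rescale so that the two factors of each commutator have equal norm. These norms then decay geometrically in $j$. By orthogonality, the commutators from Lemma~\ref{lem step} add up over all $j$ to $16$ commutators. Those from \eqref{eq move} add up to six for even $j$ and six for odd $j$. The total is $6+16+12=34$, and the norm bound is universal.
\end{proof}

Two more lemmas are needed for a single commutator. The first is a substitute for a partition of the identity into small projections.

\begin{lemma}\label{lem partition}
Let $0\ne f_i\lhd g_i$ for $i$ in a finite set $\Lambda$, with the $g_i$ mutually orthogonal, and let $0\ne b\in\A_+$. Then there are a finite set $J$ and mutually orthogonal positive contractions $h_l$, $l\in\Lambda\sqcup J$, such that
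\[
 f_i\lhd h_i\in\her(g_i)\ \ (i\in\Lambda),\qquad h_j\precsim b\ \ (j\in J),\qquad1-\sum_lh_l\precsim b.
\]
\end{lemma}

\begin{proof}
Choose orthogonal nonzero positive $b',c\in\her(b)$, and work in $\Q_c$. Let $a_i$ be the sequence given by Lemma~\ref{lem quotient}(c) for $f_i\lhd g_i$, and put $a=\sum a_i$. By the same lemma, $\her(\pi(b'))$ contains a full projection. So (F4) gives $1-\pi(a)=\sum_{j=1}^Np_j$ with projections $p_j\precsim\pi(b')$.

Let $k'$ be a self-adjoint lift of $\sum jp_j$, and put $k=(1-2a)_+k'(1-2a)_+$. Define
\[
 \tilde h_i=(2a_i-1)_+\quad(i\in\Lambda),\qquad\tilde h_j=(1-3|k-j|)_+\quad(j\in J:=\{1,\dots,N\}).
\]
These are mutually orthogonal lifts of the projections $\pi(a_i)$ and $p_j$. In particular, $1-\sum\tilde h_l\in\I$.

Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Then $1-\sum\chi(\tilde h_l)$ is negligible. By Lemma~\ref{lem quotient}(b), $\chi(\tilde h_j)_n\precsim b'\oplus c\precsim b$ for $j\in J$ and large $n$. So we may take $h_l=\chi(\tilde h_l)_n$ with $n$ large.
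\end{proof}

The second is a version without projections of \cite[Lemma 2.2]{CM}.

\begin{lemma}\label{lem isometry}
Every nonscalar $T\in\A$ is similar to an element $S$ such that, for some nonzero hereditary subalgebra $\E$,
\begin{equation}\label{eq iso}
 xSy=0\quad\text{and}\quad xS^*Sy=xy\qquad(x,y\in\E).
\end{equation}
\end{lemma}

\begin{proof}
In an irreducible representation, choose orthonormal $\xi,\eta$ with $\langle T\xi,\eta\rangle\ne0$. By Kadison's transitivity theorem and functional calculus, there are positive contractions $e$ and $f\lhd f_1$ with $ef_1=0$, $e\xi=\xi$, and $f\eta=\eta$. For small $\delta>0$, the positive part $k$ of $e(T^*f^2T-\delta)e$ is nonzero. Every $x\in\overline{ek\A}$ satisfies $x^*T^*f^2Tx\geqslant\delta x^*x$.

Choose $0\ne d\lhd g$ in $\overline{ek\A}$. Then $M=1-g^2+gT^*f^2Tg$ is invertible. The element $L=M^{-1}gT^*f^2$ satisfies $LTx=x$ and $Lx=0$ for $x\in\overline{d\A}$. Put $z=(f_1-1)TL$, so that $z^2=0$. Then $T'=(1+z)T(1-z)$ satisfies $T'x=f_1Tx$ for $x\in\overline{d\A}$.

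Let $G=(1-g^2+gT^*f_1^2Tg)^{1/2}$. It is invertible, and $G-1\in\her(e)$, so $Gf_1=f_1$. Put $S=GT'G^{-1}$. For $x,y\in\overline{d\A}$ we have $SGy=f_1Ty$, and therefore
\[
 (Gx)^*SGy=0,\qquad(SGx)^*SGy=x^*G^2y=(Gx)^*Gy.
\]
Let $\E$ be the hereditary subalgebra corresponding to the closed right ideal $G\,\overline{d\A}$.
\end{proof}

We turn to the main theorems. The proof of the first follows the plan of Cui and Ma \cite{CM}. Similarities move the diagonal of $T$ into a small corner, and the off-diagonal part is handled by Rosenblum's argument, as in \cite{Mar}. Here the spectrum of a normal element takes the place of a block decomposition.

\begin{proof}[Proof of Theorem~\ref{thm single}]
Commutators lie in $\A_0$, and nonzero scalars are not commutators by the Wintner--Wielandt theorem. The finite-dimensional case is Shoda's theorem. So let $\A$ be infinite-dimensional and let $T\in\A_0$ be nonscalar. Similarity preserves $\A_0$ and $\mathfrak c(\A)$, so we may assume that $T$ itself satisfies \eqref{eq iso}. Then $x\mapsto TxT^*$ is an injective $*$-homomorphism on $\E$ whose range is orthogonal to $\E$.

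\emph{Step 1: a normal element.} Put $K=34$. By (F3), we may assume $\E=M_{K+2}(\B)$, with matrix indices $u,v,1,\dots,K$. For $b\in\B$, write $\ent b{kl}$ for $b\otimes e_{kl}$. Choose $0\ne b_0\lhd b_1\lhd\dots\lhd b_6$ in $\B$, and orthogonal, equivalent, nonzero positive elements $\beta,\beta'\in\her(b_0)$.

Introduce one more index $w$. Lemma~\ref{lem partition} gives a finite set $J$, disjoint from the other indices, and mutually orthogonal positive contractions $h_l$ with
\begin{align*}
 \ent{b_1}{uu}&\lhd h_u\in\her(\ent{b_2}{uu}),\\
 T\ent{b_2}{uu}T^*&\lhd h_w\in\her(T\ent{b_3}{uu}T^*),\\
 \ent{b_5}{ii}&\lhd h_i\in\her(\ent{b_6}{ii})\qquad(i=v,1,\dots,K),
\end{align*}
such that $h_j\precsim\ent\beta{uu}$ for $j\in J$ and $1-h\precsim\ent\beta{uu}$, where $h=\sum_lh_l$. Choose distinct numbers $\omega_l$ of modulus one, and put $X_0=\sum_l\omega_lh_l$. This element is normal, and its spectrum lies in the union of the segments $[0,\omega_l]$.

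Let $\Pi$ be the spectral measure of $X_0$ in $\A^{**}$. We say that $x$ has \emph{left support} in a closed set $\Sigma$ if $\Pi(\Sigma)x=x$, and define \emph{right support} similarly. Let $\mathcal F$ be the span of the elements of $\A$ whose left and right supports lie in disjoint closed sets. We write $x\equiv y$ if $x-y\in\mathcal F$.

Suppose that $Z\in\mathcal F$ and that $x\in\A$ commutes with $X_0$ and $X_0^*$. We claim that
\begin{equation}\label{eq far}
 Z\in[X_0+\lambda x,\A]\qquad\text{for all sufficiently small }|\lambda|.
\end{equation}
Using a partition of unity, we may assume that $Z$ has its left and right supports in closed discs of radius $r$ about points $\mu,\mu'$ with $|\mu-\mu'|>2r$. The elements with these supports form a Banach space invariant under $[X_0+\lambda x,\,\cdot\,]$. On this space the operator is within $2r+2|\lambda|\|x\|$ of the scalar $\mu-\mu'$, so it is invertible for small $|\lambda|$. This proves \eqref{eq far}. In particular, $\mathcal F\subseteq\A_0$.

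\emph{Step 2: cutoffs.} Choose continuous functions $\chi,\psi,\psi'\colon[0,1]\to[0,1]$ as follows:
\begin{align*}
 \chi&=0\text{ on }[0,\tfrac12],&\psi&=0\text{ on }[0,\tfrac14],&\psi'&=1\text{ on }[0,\tfrac34],\\
 \chi&=1\text{ on }[\tfrac23,1],&\psi&=1\text{ on }[\tfrac13,1],&\psi'&=0\text{ on }[\tfrac56,1].
\end{align*}
Put $\chi_l=\chi(h_l)$ and $\psi_l=\psi(h_l)$. With a new index $0$, put $\chi_0=1-\chi(h)$ and $\psi_0=\psi'(h)$. All of these are functions of $X_0$. The $\chi_l$, including $\chi_0$, sum to $1$, and $\chi_l$ and $1-\psi_l$ have disjoint supports. Hence
\begin{equation}\label{eq diag}
 x\equiv\sum_l\chi_lx\psi_l\qquad(x\in\A).
\end{equation}
The supports of the $\psi_l$ with $l\neq0$ are pairwise disjoint, and $\omega_k$ is outside the support of $\psi_l$ whenever $l\ne k$.

Let $J_0=J\cup\{0\}$. By (F1), we can write $\chi_l=s_ls_l^*$ for $l\in J_0\cup\{w\}$, with
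\[
 s_j^*s_j\in\her(\ent\beta{uu})\ \ (j\in J),\qquad s_0^*s_0\in\her(\ent{\beta'}{uu}),\qquad s_w^*s_w\in\her(\ent{b_3}{vv}).
\]
Note that $s_js_0^*=0$ for $j\in J$.

\emph{Step 3: the first similarity.} Put $W=W_u+W_v$, where
\[
 W_u=\sum_{l\in J_0}s_l+\ent{b_1}{1u},\qquad W_v=s_w+\sum_{i=1}^K\ent{b_5}{iv}.
\]
The right supports of $W_u$ and $W_v$ are $\{\omega_u\}$ and $\{\omega_v\}$, and their left supports avoid both points. So $W\in\mathcal F$. By \eqref{eq iso}, $WT^*x=0$ and $WT^*Tx=Wx$ for $x\in\E$. Fix $t>0$ so small that $G=1+tWT^*$ is invertible. Then $T'=GTG^{-1}$ satisfies
\begin{equation}\label{eq column}
 T'x=Tx+tWx\qquad(x\in\overline{\E\A}).
\end{equation}
For $l=u,v,1,\dots,K$ we have $\chi_l,\psi_l\in\E$, so $\chi_lT'\psi_l=t\chi_lW\psi_l\equiv0$. Thus \eqref{eq diag} becomes
\begin{equation}\label{eq Tprime}
 T'\equiv\sum_{l\in J_0\cup\{w\}}\chi_lT'\psi_l.
\end{equation}

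\emph{Step 4: the second similarity.} Let $\gamma\in\her(b_0)$ and $\gamma_1,\dots,\gamma_K\in\her(b_4)$, to be chosen later. Put $R=R_u+R_v$, where
\[
 R_u=\sum_{l\in J_0}s_l^*T'\psi_l-\ent\gamma{u1},\qquad R_v=s_w^*T'\psi_w-\sum_{i=1}^K\ent{\gamma_i}{vi}.
\]
The left supports of $R_u$ and $R_v$ are $\{\omega_u\}$ and $\{\omega_v\}$, and their right supports avoid both points. Hence $R^2=0$ and $RT'R\in\mathcal F$.

We need two further observations on supports.
\begin{enumerate}
\item[(i)] If $x\in\overline{\ent{b_2}{uu}\A}$, then $h_wTx=Tx$. So $Tx$ has left support in $\{\omega_w\}$, which the right support of $R_u$ avoids.
\item[(ii)] If $x\in\overline{\ent{b_6}{vv}\A}$, then \eqref{eq iso} gives $h_lTx=0$ for $l=u,v,w,1,\dots,K$. So $Tx$ has left support in $\{0\}\cup\bigcup_{j\in J}[0,\omega_j]$, which the right support of $R_v$ avoids.
\end{enumerate}
It follows that $TR\in\mathcal F$ and $R_uT\psi_u=R_vT\psi_v=0$.

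Now put $T''=(1+t^{-1}R)T'(1-t^{-1}R)$, which is similar to $T$. By \eqref{eq column},
\[
 T''\equiv T'-WR+t^{-1}RT'.
\]
In $WR=W_uR_u+W_vR_v$, every cross term vanishes or lies in $\mathcal F$. So \eqref{eq Tprime} gives
\[
 T'-WR\equiv\ent\gamma{11}+\sum_{i=1}^K\ent{\gamma_i}{ii}.
\]
Using the left supports of $R_u$ and $R_v$, and then \eqref{eq column}, we also get
\[
 t^{-1}RT'\equiv t^{-1}(R_uT'\psi_u+R_vT'\psi_v)=R_uW_u+R_vW_v=\ent{D_u-\gamma}{uu}+\Big\langle D_v-\sum_{i=1}^K\gamma_i\Big\rangle_{vv}.
\]
Here $D_u\in\her(b_0)$ and $D_v\in\her(b_3)$ are defined by
\[
 \ent{D_u}{uu}=\sum_{l,l'\in J_0}s_l^*T'\psi_ls_{l'},\qquad\ent{D_v}{vv}=s_w^*T'\psi_ws_w.
\]
They do not depend on $\gamma$ or the $\gamma_i$. Altogether,
\begin{equation}\label{eq final}
 T''\equiv\ent{D_u-\gamma}{uu}+\Big\langle D_v-\sum_{i=1}^K\gamma_i\Big\rangle_{vv}+\ent\gamma{11}+\sum_{i=1}^K\ent{\gamma_i}{ii}.
\end{equation}

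\emph{Step 5: the commutator.} Applying tracial states to \eqref{eq final} shows that $\ent{D_u+D_v}{vv}\in\A_0$. By Proposition~\ref{prop sums} for the pair $\ent{b_3}{vv}\lhd\ent{b_4}{vv}$,
\[
 D_u+D_v=\sum_{i=1}^K[x_i,y_i],\qquad x_i,y_i\in\her(b_4).
\]
Choose $\gamma=D_u$, $\gamma_1=[x_1,y_1]-D_u$, and $\gamma_i=[x_i,y_i]$ for $i\geqslant2$. Put $x=\sum_i\ent{x_i}{ii}$ and $y=\sum_i\ent{y_i}{ii}$. Then \eqref{eq final} reads $T''=[x,y]+Z$ with $Z\in\mathcal F$.

Both $x$ and $y$ commute with $X_0$ and $X_0^*$, because $h_i$ acts as a unit on $\ent{x_i}{ii}$ and $\ent{y_i}{ii}$. By \eqref{eq far}, there are $\lambda>0$ and $Y\in\A$ with $Z=[X_0+\lambda x,Y]$. Therefore
\[
 T''=[X_0+\lambda x,\;Y+\lambda^{-1}y].
\]
Since $T$ is similar to $T''$, it is a single commutator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm sums}]
Apply Proposition~\ref{prop sums} with $f=g=1$.
\end{proof}

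The corollary now follows by Ozawa's argument \cite{Oza}.

\begin{proof}[Proof of Corollary~\ref{cor ultra}]
Let $\sigma\in\mathcal T(\A_\omega)$, and let $a=(a_n)$ be a bounded sequence of positive elements. By \cite[Theorem 2.9]{CP}, the distance from $a_n$ to $\A_0$ is $t_n=\max_{\tau\in\mathcal T(\A)}\tau(a_n)$. By Theorem~\ref{thm sums}, every bounded sequence in $\A_0$ is a finite sum of commutators in $\A_\omega$. Hence $\sigma(a)\leqslant\lim_\omega t_n$, and the right side is the value of a limit trace at $a$. After adding scalars, we see that every self-adjoint $a\in\A_\omega$ satisfies $\sigma(a)\leqslant\tau(a)$ for some limit trace $\tau$. The limit traces form a convex set, so the Hahn--Banach theorem places $\sigma$ in their weak$^*$ closure.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{APRT} R. Antoine, F. Perera, L. Robert, and H. Thiel, \emph{Traces on ultrapowers of $C^*$-algebras}, J. Funct. Anal. 286 (2024).
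\bibitem{AP} P. Ara and E. Pardo, \emph{Refinement monoids with weak comparability and applications to regular rings and $C^*$-algebras}, Proc. Amer. Math. Soc. 124 (1996).
\bibitem{BFGM} U. Bader, A. Furman, T. Gelander, and N. Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. 198 (2007).
\bibitem{BHV} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982).
\bibitem{BR} B. Blackadar and M. R{\o}rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras}, J. Algebra 152 (1992).
\bibitem{BrPe} A. Brown and C. Pearcy, \emph{Structure of commutators of operators}, Ann. of Math. 82 (1965).
\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. 99 (1991).
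\bibitem{Bur} B. Burgstaller, \emph{Self-commutators and sharp factor norms in the Jiang--Su algebra}, arXiv:2612.07275.
\bibitem{CM} L. Cui and M. Ma, \emph{Single commutators in $C^*$-algebras}, arXiv:2609.14585.
\bibitem{CP} J. Cuntz and G. K. Pedersen, \emph{Equivalence and traces on $C^*$-algebras}, J. Funct. Anal. 33 (1979).
\bibitem{Dob} H. Dobbertin, \emph{Refinement monoids, Vaught monoids, and Boolean algebras}, Math. Ann. 265 (1983).
\bibitem{DHR} K. Dykema, U. Haagerup, and M. R{\o}rdam, \emph{The stable rank of some free product $C^*$-algebras}, Duke Math. J. 90 (1997).
\bibitem{EHT} G. A. Elliott, T. M. Ho, and A. S. Toms, \emph{A class of simple $C^*$-algebras with stable rank one}, J. Funct. Anal. 256 (2009).
\bibitem{Fac} T. Fack, \emph{Finite sums of commutators in $C^*$-algebras}, Ann. Inst. Fourier 32 (1982).
\bibitem{Fu} X. Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, arXiv:2512.23911.
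\bibitem{Goo} K. R. Goodearl, \emph{Partially ordered abelian groups with interpolation}, Amer. Math. Soc., 1986.
\bibitem{Haa1} U. Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. 37 (1975).
\bibitem{Haa2} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
\bibitem{HM} U. Haagerup and M. Musat, \emph{On the best constants in noncommutative Khintchine-type inequalities}, J. Funct. Anal. 250 (2007).
\bibitem{KNZ} V. Kaftal, P. W. Ng, and S. Zhang, \emph{Commutators and linear spans of projections in certain finite $C^*$-algebras}, J. Funct. Anal. 266 (2014).
\bibitem{LN} C. G. Li and Z. Niu, \emph{Stable rank of $\mathrm C(X)\rtimes\Gamma$}, arXiv:2008.03361.
\bibitem{Mar} L. W. Marcoux, \emph{Sums of small number of commutators}, J. Operator Theory 56 (2006).
\bibitem{NR} P. W. Ng and L. Robert, \emph{Sums of commutators in pure $C^*$-algebras}, M\"unster J. Math. 9 (2016).
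\bibitem{Oli} B. Olivier, \emph{Kazhdan's property (T) with respect to non-commutative $L_p$-spaces}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, 2026, github.com/openai/math.
\bibitem{Oza} N. Ozawa, \emph{Dixmier approximation and symmetric amenability for $C^*$-algebras}, J. Math. Sci. Univ. Tokyo 20 (2013).
\bibitem{PR} F. Perera and M. R{\o}rdam, \emph{AF-embeddings into $C^*$-algebras of real rank zero}, J. Funct. Anal. 217 (2004).
\bibitem{Rav} A. G. Ravnanger, \emph{Approximation by commutators in selfless $C^*$-algebras}, arXiv:2610.30199.
\bibitem{Rob} L. Robert, \emph{Nuclear dimension and sums of commutators}, Indiana Univ. Math. J. 64 (2015).
\bibitem{Ror1} M. R{\o}rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992).
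\bibitem{Ror2} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).
\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010).
\bibitem{SWZ} H. Shen, J. Wang, and L. Zhi, \emph{A dimension-independent commutator bound}, arXiv:2609.09938.
\bibitem{Sho} K. Shoda, \emph{Einige S\"atze \"uber Matrizen}, Japan. J. Math. 13 (1936).
\bibitem{Tom} A. S. Toms, \emph{On the classification problem for nuclear $C^*$-algebras}, Ann. of Math. 167 (2008).
\bibitem{Tra} T. Tran, \emph{Quantum expanders and dimension-free commutator bounds}, arXiv:2609.20161.
\bibitem{Vil} J. Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. 154 (1998).
\bibitem{WFY} S. Wen, J. Fang, and Z. Yao, \emph{A stronger version of Dixmier's averaging theorem and some applications}, J. Funct. Anal. 287 (2024).
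\bibitem{Zha} S. Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory 24 (1990).

\end{thebibliography}

\end{document}
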